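# Sharp interface limit of the renormalized Cahn–Hilliard–Cook equation in the full small noise regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two dimensional Cahn–Hilliard equation forced by $\varepsilon^\sigma$ times the divergence of space-time white noise converges to the Mullins–Sekerka flow for every $\sigma>\frac12$. The amplitude may even be within a power of $|\log\varepsilon|$ of the critical size $\varepsilon^{1/2}$. The equation is Wick renormalized, the noise is not mollified, and the initial data are in local equilibrium. Convergence holds as long as the limiting flow is smooth. For arbitrary times, the limit points satisfy a De Giorgi inequality in the mean.

**Keywords:** Cahn–Hilliard–Cook equation, singular noise, sharp interface limit, Mullins–Sekerka/Hele-Shaw problem, $\Phi^4_2$ measure.

## 1 Introduction

On the torus $\mathcal D=\mathbb R^2/\mathbb Z^2$ we study
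$$du^\varepsilon=\Delta\Big(-\varepsilon\Delta u^\varepsilon+\frac1\varepsilon:\!f(u^\varepsilon)\!:\Big)dt+\sqrt{2\varepsilon\theta}\,\nabla\cdot dW. \tag{1.1}$$
Here $f=F'$ with $F(u)=\frac14(u^2-1)^2$, and $W$ is a cylindrical Wiener process on $L^2(\mathcal D;\mathbb R^2)$. Solutions are distributions, and the colons denote Wick renormalization. This is Cook's model of phase separation with thermal noise [Co], also called Model B [HH].

In the length unit $\varepsilon$ and the time unit $\varepsilon^3$, the parameter $\theta=\theta_\varepsilon$ is the temperature. The customary amplitude $\varepsilon^\sigma$ corresponds to $\theta=\frac12\varepsilon^{2\sigma-1}$. Thus the noise is small on the scale of the interface exactly when $\sigma>\frac12$.

Without noise, solutions converge to a function $\bar\chi=\pm1$ whose interface $\bar\Gamma_t$ solves the Mullins–Sekerka problem [ABC]:
$$\partial_t\bar\chi=\Delta\bar w\ \text{ in }\mathcal D,\qquad \bar w=-\frac\tau2\operatorname{div}\mathbf n\ \text{ on }\bar\Gamma_t,\qquad \tau=\int_{-1}^1\sqrt{2F}=\frac{2\sqrt2}3. \tag{1.2}$$
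The normal $\mathbf n$ points into $\{\bar\chi=1\}$. The first equation says that $\bar w$ is harmonic off $\bar\Gamma_t$ and that the normal velocity is $-\frac12(\partial_{\mathbf n}\bar w^+-\partial_{\mathbf n}\bar w^-)$.

Baňas, Yang and Zhu [BYZ] obtained this limit for $\sigma>\frac{26}3$, after mollifying the divergence-type noise on a scale no smaller than a power of $\varepsilon$. They regarded the unmollified equation as inaccessible, and they singled out $\sigma\le1$ as an open range. In that range the noise is expected to displace the interface by at least its own width, which obstructs linearization around a deterministic profile.

We remove the mollification and treat the whole range $\sigma>\frac12$. The proof follows the free energy of the *law* of $u^\varepsilon$, which decreases by reversibility. It has four parts.

1. A coupling reduces (1.1) to a system with polynomially many Fourier modes.
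2. The free energy is bounded below by $\tau$ times the length of the interface.
3. Its dissipation is bounded below through the Gibbs–Thomson law, the second equation in (1.2). This is the main step. The thermal part of the stress tensor has size at least $\theta/\varepsilon$, which diverges for $\sigma<1$, and we must show that it cancels up to $o(1)$. We do so by coupling the law in $L^1$ to log-concave measures adapted to the random interface.
4. A weak–strong uniqueness argument identifies the limit. It does not need integer multiplicities.

Unlike [BYZ], we use periodic boundary conditions and random initial data, and we give no rate. For $\sigma\le\frac12$ one expects the values $\pm1$ and the constant $\tau$ to change. We prove nothing in that range.

Section 2 reviews earlier work and Section 3 fixes notation. The results are stated in Section 4 and proved in Section 5.

## 2 Overview of existing results

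For the deterministic equation, Chen [Ch] proved global convergence to varifold solutions. Le [Le] applied the Sandier–Serfaty scheme for gradient flows [SS]. Hensel and Stinson [HS] introduced solutions of De Giorgi type. Fischer, Hensel, Laux and Simon [FHLS] proved weak–strong uniqueness for these solutions, whose varifolds are integral. In Section 5.6 we use their relative energy and their distinction between good and bad times. Our limits are not known to be integral, so we need a different regularity argument.

Antonopoulou, Blömker and Karali [ABK] treated trace-class noise, with $\sigma>\frac{23}3$ in the plane, and conjectured a stochastic limit at $\sigma=1$. Non-conservative white noise with large $\sigma$ is covered by [BYZ] and by Baňas and Mukam [BM]. Yang and Zhu [YZ] reached $\sigma>\frac12$ for $H^1$-valued Wiener processes, with limits in Chen's class, and identified the limit under radial symmetry. Their proof applies Itô's formula to the energy, which is infinite for (1.1). Well-posedness of the renormalized equation is due to Röckner, Yang and Zhu [RYZ]. Interface motion in Model B is discussed by Spohn [Sp]. We know of no earlier sharp interface limit for (1.1), for any $\sigma$.

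We borrow several other ideas.

- Entropy methods for hydrodynamic limits go back to [GPV, Ya]. See [Fa, MS] for their gradient flow form.
- Expanding $\Phi^4_2$ around a configuration of signs is due to Glimm, Jaffe and Spencer [GJS]. Related equilibrium estimates of surface order are in [BBP, CGW].
- We also use generalized couplings [BKS], the generator form of Stein's method [Ba], and time reversal [Fö].

## 3 Notations and preliminaries

Put $L=1/\varepsilon$ and $\ell=\log L$. We always take $L$ large and assume, for some fixed $b>0$, that
$$L^{-b}\le\theta\le\ell^{-30}. \tag{3.1}$$
Constants $C$, and those implicit in $\lesssim$ and $\simeq$, do not depend on $L$.

Most of the proof concerns the rescaled field $u(t,x)=u^\varepsilon(t/L^3,x/L)$ on $\mathcal D_L=\mathbb R^2/L\mathbb Z^2$. It solves (1.1) with $\varepsilon=1$. Integrals and the norms $\|\cdot\|_q$ are not normalized. We write $m(g)$ for the average of $g$, and set $P_0g=g-m(g)$ and $\|g\|_{-1}=\|(-\Delta)^{-1/2}P_0g\|_2$. A prime on a functional denotes its $L^2$-gradient, and $\operatorname{Ent}$ is relative entropy. Convolution kernels live on $\mathbb R^2$ and are measured in the submultiplicative norm $\|k\|_*=\int(1+|x|)|k|$. Set
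$$\Lambda=2-\Delta,\quad \|g\|_\Lambda^2=\langle g,\Lambda g\rangle,\quad V_0(a)=F(a)-a^2,\quad e(v)=\tfrac12|\nabla v|^2+F(v),\quad\mathcal E(v)=\int e(v).$$

**Renormalization.** Let $\gamma$ be the centred Gaussian measure with covariance $\theta\Lambda^{-1}$. Fix a smooth radial $j$ with $0\le j\le1$, equal to $1$ on $\{|k|\le1\}$ and supported in $\{|k|\le2\}$. For dyadic $N\ge2$ let $J_N=j(-i\nabla/N)$ and
$$c_N=\mathbb E_\gamma(J_Nu(x))^2\lesssim\theta\log N,\qquad V_N(a)=V_0(a)-\tfrac32c_N(a^2-1),\qquad \mathcal V_N(u)=\int \big(V_N(J_Nu)+\tfrac34c_N^2\big).$$
For $N\le N'$ we have
$$\|\mathcal V_N-\mathcal V_{N'}\|_{L^2(\gamma)}+\|\Lambda^{-1/2}(\mathcal V_N'-\mathcal V_{N'}')\|_{L^2(\gamma;L^2)}\lesssim LN^{-1/2}. \tag{3.2}$$
This follows from $\mathbb E[:\!X^k\!:\,:\!Y^k\!:]=k!(\mathbb EXY)^k$, because the smoothed Green functions involved are bounded in $L^2\cap L^6$ and differ by $O(N^{-1})$ in $L^2$.

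Let $\mathcal V_\infty=\lim\mathcal V_N$, and define probability measures $\Pi_N\propto e^{-\mathcal V_N/\theta}\gamma$ for $N\le\infty$. Then $\Pi=\Pi_\infty$ is the $\Phi^4_2$ measure. We use the same symbol for its rescaling to $\mathcal D$. The equation
$$du^N=\Delta\big(\Lambda u^N+\mathcal V_N'(u^N)\big)dt+\sqrt{2\theta}\,\nabla\cdot dW \tag{3.3}$$
consists of a finite-dimensional diffusion and an Ornstein–Uhlenbeck process. It is reversible for $\Pi_N$. As usual [DD, RYZ], the solution of (1.1) is the limit of $u^N$ as $N\to\infty$ with $\varepsilon$ fixed. We only use convergence in law in $C([0,T];H^{-1})$, which also follows from Lemma 5.2.

Let $\mathcal B$ be the set of nonconstant $\chi\in BV(\mathcal D;\{\pm1\})$. For $\chi\in\mathcal B$, we denote by $\Gamma$ its reduced boundary, by $\mathcal H_\Gamma$ the length measure on $\Gamma$, and by $|\Gamma|$ the length. The normal $\mathbf n$ satisfies $\nabla\chi=2\mathbf n\mathcal H_\Gamma$, and $\mathbf t=\mathbf n^\perp$.

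We use four classical results.

- **(F1)** [Mo2] If $\mathcal E(v_L)\lesssim L$ as $L\to\infty$, a subsequence of $v_L(L\cdot)$ converges in $L^2(\mathcal D)$ to some $\chi\in BV(\mathcal D;\{\pm1\})$. Along it, every limit of the measures $Le(v_L)(Lx)dx$ dominates $\tau\mathcal H_\Gamma$.
- **(F2)** [Mo1] Bounded solutions of $\Delta v=f(v)$ on $\mathbb R^2$ satisfy $\frac12|\nabla v|^2\le F(v)$.
- **(F3)** [BGL] Let $\nu\propto e^{-H/\theta}$ on a Euclidean space, with $H''\ge\kappa>0$. Then $\operatorname{Var}_\nu\phi\le\frac\theta\kappa\mathbb E_\nu|\nabla\phi|^2$, and $\frac\kappa2W_2(\mu,\nu)^2\le\theta\operatorname{Ent}(\mu|\nu)$ for every $\mu$.
- **(F4)** [Si] A Hilbert space valued polynomial $Y$ of degree at most four satisfies $\|Y\|_{L^p(\gamma)}\le p^2\|Y\|_{L^2(\gamma)}$ for $p\ge2$.

## 4 The sharp interface limit for the divergence-type noise

**Definition 4.1.** Initial laws $\mu_0^\varepsilon\ll\Pi$ are *in local equilibrium with profile* $\chi_0\in\mathcal B$ if $u^\varepsilon(0)\to\chi_0$ in $H^{-1}(\mathcal D)$ in probability and
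$$\mu^\varepsilon_0\Big(\varepsilon\theta\log\frac{d\mu_0^\varepsilon}{d\Pi}>\tau|\Gamma_0|+\kappa\Big)\to0\qquad\text{for every }\kappa>0.$$

This is the usual condition that the initial energy is asymptotically that of the interface, with free energy in place of energy. It holds for the Gibbs measure conditioned on the macroscopic profile.

**Proposition 4.2.** If $\Gamma_0$ is smooth and $r_\varepsilon\to0$ slowly enough, the laws $\Pi(\,\cdot\mid\|u-\chi_0\|_{H^{-1}}\le r_\varepsilon)$ are in local equilibrium with profile $\chi_0$.

**Theorem 4.3 (Main Theorem).** Assume (3.1). Let $\bar\chi$ be a solution of (1.2) on $[0,T]$ whose interface is a smooth family of nonempty compact embedded curves, not necessarily connected. Let $u^\varepsilon$ solve (1.1), with initial laws in local equilibrium with profile $\bar\chi(0)$. Then
$$\sup_{t\le T}\|u^\varepsilon(t)-\bar\chi(t)\|_{H^{-1}(\mathcal D)}\to0\quad\text{in probability as }\varepsilon\to0.$$

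**Remark 4.4.** Condition (3.1) covers the amplitude $\varepsilon^\sigma$ for every $\sigma>\frac12$, and also $\varepsilon^{1/2}|\log\varepsilon|^{-15}$. In particular, this noise produces no stochastic correction at $\sigma=1$.

Theorem 4.3 will follow from a statement valid past singularities. As in [Ch], we formulate the Gibbs–Thomson law with measures. A *Gibbs–Thomson triple* for $\chi\in\mathcal B$ consists of $w\in H^1(\mathcal D)$, a finite measure $\mathfrak e$, and a symmetric matrix-valued measure $\Sigma$, such that
$$0\le\Sigma\le\mathfrak e\,\mathrm{Id},\qquad\tau\mathcal H_\Gamma\le\mathfrak e\le\operatorname{tr}\Sigma,\qquad\int\nabla B:d\Sigma=\int\chi\operatorname{div}(wB)\quad\forall B\in C^1(\mathcal D;\mathbb R^2). \tag{4.1}$$
The classical case is $\mathfrak e=\tau\mathcal H_\Gamma$ and $\Sigma=\tau\,\mathbf t\otimes\mathbf t\,\mathcal H_\Gamma$. For $\alpha>0$ let
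$$\mathcal S_\alpha(\chi)=\inf\big\{\tfrac12\|\nabla w\|_2^2+\alpha\,\mathfrak e(\mathcal D)\big\}\in(0,\infty],$$
the infimum being over all such triples. The conditions (4.1) are closed under weak limits, and a field $B$ with $\int\chi\operatorname{div}B\ne0$ controls $m(w)$. Hence $\mathcal S_\alpha$ is lower semicontinuous on $\mathcal B$.

**Theorem 4.5.** Assume (3.1), let the initial laws be in local equilibrium with profile $\chi_0\in\mathcal B$, and let $T>0$ be arbitrary. Along any sequence $\varepsilon\to0$ the laws of $u^\varepsilon$ are tight in $C([0,T];H^{-1})$. Every limit $\chi$ takes values in $\mathcal B$, starts from $\chi_0$, and satisfies, for all $\alpha>0$,
$$\mathbb E\Big[\int_0^Te^{-\alpha t}\Big(\tfrac12\|\partial_t\chi\|_{-1}^2+\mathcal S_\alpha(\chi_t)\Big)dt+e^{-\alpha T}\tau|\Gamma_T|\Big]\le\tau|\Gamma_0|. \tag{4.2}$$

This is De Giorgi's energy–dissipation inequality for (1.2), with an exponential weight and in the mean.

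## 5 The proof of the Main Theorem

### 5.1 Reduction to finitely many modes

Below, $K$ denotes a fixed constant.

**Lemma 5.1.**

(i) $\|d\Pi_N/d\gamma\|_{L^2(\gamma)}\le e^{CL^3/\theta}$ for all $N\le\infty$.

(ii) If $\mu\le e^{KL/\theta}\Pi_N$ is a probability measure and $Y$ is as in (F4), then $\|Y\|_{L^p(\mu)}\le C_p(L^3/\theta)^2\|Y\|_{L^2(\gamma)}$.

(iii) For a large fixed $A$ there is a set $\mathcal A$ such that, whenever $L^A\le N\le\infty$, we have $\Pi_N(\mathcal A^c)\le e^{-L^2/\theta}$ and $e^{-3}\le d\Pi/d\Pi_N\le e^3$ on $\mathcal A$.

*Proof.* By (3.2) and (F4), for $M\le N$,
$$\gamma(|\mathcal V_M-\mathcal V_N|>\theta)\le C\exp\big(-C^{-1}(\theta/L)^{1/2}M^{1/4}\big). \tag{5.1}$$
We follow Nelson's argument. Pointwise, $\mathcal V_M\ge-CL^2\log^2M$. For $r\ge L^3$ choose $\log M\simeq\sqrt r/L$ so that this lower bound exceeds $1-r$. Then (5.1) gives $\gamma(\mathcal V_N\le-r)\le e^{-3r/\theta}$; if $N\le M$ the event is empty. Jensen's inequality gives $\mathbb E_\gamma e^{-\mathcal V_N/\theta}\ge e^{-L^2/\theta}$. This proves (i).

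For (ii), take $q\simeq L^3/\theta$. Interpolation between $L^1$ and $L^2$ bounds $d\mu/d\gamma$ in $L^{q/(q-1)}(\gamma)$ by a constant. Apply Hölder's inequality and (F4) with exponent $pq$.

For (iii), let $\mathcal A=\bigcap_{N\ge L^A}\{|\mathcal V_N-\mathcal V_\infty|\le\theta\}$. By (5.1), $\gamma(\mathcal A^c)\le e^{-L^4/\theta}$ for large $A$. Part (i) now bounds $\Pi_N(\mathcal A^c)$. The normalizing constants of $\Pi_N$ and $\Pi$ therefore differ by a factor of at most $e^2$. □

**Lemma 5.2.** Let $N\le N'$, and start $u^N$ and $u^{N'}$ from the same law $\mu_0\le e^{KL/\theta}\Pi_{N'}$. In the original variables, the Prokhorov distance between their laws on $C([0,T];H^{-1})$ is at most $CL^CN^{-1/4}$, with $C$ independent of $N,N'$.

*Proof.* Let $\tilde u$ solve (3.3) at level $N$, with the same noise and initial value as $u^{N'}$ and with the extra drift $\lambda y$, where
$$y=u^{N'}-\tilde u,\qquad\lambda=6(1+c_N)^2.$$
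Then $y$ is a trigonometric polynomial with mean zero. Put $r=(\mathcal V'_{N'}-\mathcal V_N')(u^{N'})$. Since $V_N''\ge-3(1+c_N)$,
$$\tfrac12\tfrac d{dt}\|y\|_{-1}^2+\lambda\|y\|_{-1}^2+\|y\|_\Lambda^2\le3(1+c_N)\|y\|_2^2+\|\Lambda^{-1/2}r\|_2\|y\|_\Lambda .$$
Using $\|y\|_2^2\le\|y\|_{-1}\|y\|_\Lambda$, we get $\frac d{dt}\|y\|_{-1}^2+2\|y\|_{-1}^2\le\|\Lambda^{-1/2}r\|_2^2$.

The density bound on $u^{N'}$ persists in time. So (3.2) and Lemma 5.1(ii) give
$$\mathbb E\sup_{t\le L^3T}\|y\|_{-1}^2+\mathbb E\int_0^{L^3T}\|y\|_{-1}^2dt\le CL^CN^{-1}.$$
Now $\tilde u$ solves the unmodified equation (3.3), with $W$ shifted by an adapted drift of norm $\lambda\|y\|_{-1}/\sqrt{2\theta}$. By Girsanov's theorem, the relative entropy of its law with respect to that of $u^N$ is at most $\frac{\lambda^2}{4\theta}\mathbb E\int\|y\|_{-1}^2$. Pinsker's inequality concludes the proof. □

For fixed $L$, any $\mu_0\ll\Pi$ is a total variation limit of laws that satisfy the hypothesis for some $K$ and all $N'$, because $\sup_N|\mathcal V_N|<\infty$ almost surely. So the laws of $u^N$ do converge.

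**From now on** we fix a large $A$ and a dyadic $N\in[L^A,2L^A)$, and write $J,V,c$ for $J_N,V_N,c_N$. Let $\mathcal X$ be the space of real trigonometric polynomials with frequencies $|k|\le2N$, and let $P$ be the projection onto it. On $\mathcal X$ put
$$H(u)=\tfrac12\|u\|_\Lambda^2+\int V(Ju),\qquad\pi=Z^{-1}e^{-H/\theta}du.$$
By Nikolskii's inequality, $\|g\|_p\simeq\|g\|_\infty$ on $\mathcal X$ for $p\ge\ell$.

By Definition 4.1 and Lemma 5.1(iii), we may condition the initial value on an event of probability $1-o(1)$ and assume that, for all $N'\ge N$,
$$\mu_0\le e^{(\tau|\Gamma_0|+o(1))L/\theta}\,\Pi_{N'},\qquad|m(u)|\le m_1<1\quad\text{a.s.} \tag{5.2}$$
Lemma 5.2 lets us replace the solution by $u^N$. The Ornstein–Uhlenbeck process $(1-P)u^N$ satisfies $\mathbb E\sup_t\|(1-P)u^N\|_{-1}\le L^CN^{-1/2}$, with $C$ independent of $A$. This follows from Lemma 5.1(ii) for its initial value and the standard bound for the stochastic convolution. It therefore suffices to prove Theorem 4.5 for $u=Pu^N$, which solves
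$$du=\Delta H'(u)\,dt+\sqrt{2\theta}\,P\nabla\cdot dW. \tag{5.3}$$

An event is *negligible* if its probability is $O(L^{-q})$ for every $q$. By Lemma 5.1(ii) and Hölder's inequality, such events contribute $O(L^{-q})$ to the expectations below, and we discard them without comment. Finally put
$$\delta=\ell^{-10},\qquad\text{so that }c\le\delta^2\text{ and }\theta\le\delta^3.$$

### 5.2 Estimates for the reference measures

Divide $\mathcal D_L$ into $\lfloor L\rfloor^2$ equal squares $Q$, and write $m_Q$ for the average over $Q$. A *label* is a function $\omega$ with a constant value $\omega_Q=\pm1$ on each square. Let $n_\omega$ be the number of adjacent pairs of squares with opposite signs.

Fix a Schwartz probability density $\varrho$ with Fourier support in the unit ball. The *smoothed label* $s=\varrho*\omega$ satisfies $|s|\le1$ and $Js=s$, and it has bounded derivatives. Since the total variation of $\omega$ is $\simeq n_\omega$,
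$$\|s(\cdot+y)-\omega\|_1\lesssim(1+|y|)n_\omega,\qquad\|1-s^2\|_1+\|\nabla s\|_1+\|\Delta s\|_1\lesssim n_\omega. \tag{5.4}$$

**Lemma 5.3.** If $\omega_Qm_Q(v)\ge-\frac34$ for all $Q$, then
$$n_\omega+\#\{Q:|m_Q(v)|\le\tfrac34\}+\|v-s\|_\Lambda^2+\|v-s\|_4^4\lesssim\mathcal E(v).$$

*Proof.* Let $\mathcal O$ be a union of two adjacent squares, and let $a=\int_{\mathcal O}e(v)$. By Poincaré's inequality and $(|v|-1)^2\le4F(v)$, the function $v$ is within $C\sqrt a$ of $1$ or $-1$ in $H^1(\mathcal O)$. If $a$ is below a small constant, this sign equals $\omega$ on both squares and both averages exceed $\frac34$ in modulus. Otherwise $\int_{\mathcal O}(1+v^4)\lesssim a$. In either case $\int_{\mathcal O}(|v-\omega|^2+|v-\omega|^4)\lesssim a$. Sum over $\mathcal O$ and use (5.4). □

Let $\eta$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For any measurable $s:\mathcal D_L\to[-1,1]$ define
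$$p_s(a)=s(a^3-3ca)+\tfrac14a^4-\tfrac32ca^2,\qquad U_s(a)=\eta(a/\delta)p_s(a),$$
$$H_s(z)=\tfrac12\|z\|_\Lambda^2+\int U_s(Jz),\qquad\nu_s=Z_s^{-1}e^{-H_s/\theta}dz\quad\text{on }\mathcal X.$$
The measure $\nu_s$ describes fluctuations around the phase $s$. We have $|\partial_a^iU_s|+|\partial_s\partial_a^iU_s|\lesssim\delta^{3-i}$, and hence $H_s''\ge(1-C\delta)\Lambda$. Also, $\nu_{-s}$ is the image of $\nu_s$ under $z\mapsto-z$.

**Lemma 5.4.** There are fields $z^s$ with laws $\nu_s$, on one probability space, with the following properties.

(i) $\sup_s\|z^s\|_\infty$ has bounded moments and is at most $\delta/\ell$ outside a negligible event.

(ii) $|z^s-z^{s'}|+|Jz^s-Jz^{s'}|\le k*|s-s'|$, for a deterministic kernel $k$ with $\|k\|_*\lesssim\delta^2$.

(iii) If $s=\varrho*\omega$, then $\theta|\log(Z_s/Z_1)|\lesssim\delta n_\omega$.

*Proof.* The measure $\nu_s$ is invariant for
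$$dz=-\big(z+\Lambda^{-1}JU_s'(Jz)\big)dr+\sqrt{2\theta}\,\Lambda^{-1/2}d\widetilde W, \tag{5.5}$$
where $\widetilde W$ is a standard Brownian motion in $\mathcal X$. Let $z^G$ be the stationary solution with $U_s$ removed. By contraction in $L^\infty$, the stationary solutions of (5.5) are determined by
$$z^s(r)=z^G(r)-\int_{-\infty}^re^{r'-r}\Lambda^{-1}JU_s'(Jz^s(r'))\,dr'.$$
We take $z^s=z^s(0)$.

We have $\|z^s-z^G\|_\infty\lesssim\delta^2$, and $z^G(x)$ has variance $\lesssim\theta\ell\le\ell^{-29}$. Gaussian moment bounds for $\|z^G\|_p$ with $p\simeq\ell^2$ give (i).

The function $D=\sup_r|z^s(r)-z^{s'}(r)|$ satisfies $D\le k_0*(\delta D+\delta^2|s-s'|)$ with $\|k_0\|_*\lesssim1$. Iteration gives (ii).

For (iii), let $g(a)=\eta(a/\delta)(a^3-3ca)$. For $0\le r\le1$,
$$\frac d{dr}\,\theta\log Z_{rs}=-\int s(x)\,\mathbb E\,g(Jz^{rs}(x))\,dx.$$
At each $x$, replace the function $s$ by the constant $\omega(x)$. By (ii) and (5.4), the integral changes by $O(\delta^2n_\omega)$. Since $g$ is odd, the new expression equals $\frac d{dr}\theta\log Z_r$. Integrate in $r$. □

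For a vector field $X$ on $\mathcal X$, let $\operatorname{div}_0X=\operatorname{tr}(P_0\,DX\,P_0)$. This is the divergence at fixed mass.

**Lemma 5.5.** Let $\zeta,g$ be integrable random elements of $\mathcal X$ such that
$$\mathbb E\langle H_s'(\zeta)-g,X(\zeta)\rangle=\theta\,\mathbb E\operatorname{div}_0X(\zeta)\qquad\text{for all }X\in C_b^1(\mathcal X;\mathcal X).$$
Then $\zeta$ can be coupled with $z\sim\nu_s$ so that $\mathbb E\|\zeta-z\|_1\lesssim L+\mathbb E\|g\|_1$.

*Proof.* Let $\beta$ be an independent standard Gaussian and put $\tilde\zeta=\zeta+\beta/L$. The constant $1/L$ is a unit vector. Integration by parts in $\beta$ gives the same identity for $\tilde\zeta$, with the full divergence and with
$$\tilde g=g+H_s'(\tilde\zeta)-H_s'(\zeta)-\theta\beta/L .$$
Note that $\mathbb E\|\tilde\zeta-\zeta\|_1+\mathbb E\|\tilde g-g\|_1\lesssim L$.

Let $\phi$ be smooth, with bounded derivatives, and $1$-Lipschitz for $\|\cdot\|_1$. Let $\phi_r$ be its image under the semigroup of (5.5). Since $|U_s''|\lesssim\delta$, the flow of (5.5) contracts $L^1$ distances by the factor $e^{-r/2}$. So $\phi_r$ is $e^{-r/2}$-Lipschitz. Taking $X=\Lambda^{-1}\phi_r'$ gives
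$$\Big|\frac d{dr}\mathbb E\phi_r(\tilde\zeta)\Big|=|\mathbb E\langle\Lambda^{-1}\tilde g,\phi_r'(\tilde\zeta)\rangle|\le e^{-r/2}\,\mathbb E\|\tilde g\|_1.$$
Integrate over $r>0$ and apply Kantorovich duality. □

### 5.3 Estimate for the Gibbs measure

For $v\in\mathcal X$ let $\mathcal E_J(v)=\frac12\|v\|_\Lambda^2+\int V_0(Jv)$. Since $0\le j\le1$,
$$\mathcal E_J(v)\ge\mathcal E(Jv)+\tfrac12\|v-Jv\|_\Lambda^2. \tag{5.6}$$
We measure the interfacial energy of a noisy field by
$$\Phi(u)=\min\{\mathcal E_J(v):v\in\mathcal X,\ \|u-v\|_\infty\le\delta/\ell\}.$$
Note that $\|z\|_\infty\le\delta/\ell$ implies $\|Jz\|_\infty\le\delta/4$.

**Proposition 5.6.** We have $Z\le e^{C/\theta}Z_1$ and
$$\pi(\Phi\ge r)\le\exp\big(-[(1-C\delta)r-C]/\theta\big)\qquad\text{for }r\ge0.$$
Moreover, every probability measure $\mu$ on $\mathcal X$ satisfies
$$(1-C\delta)\,\mathbb E_\mu\Phi\le\theta\operatorname{Ent}(\mu|\pi)+C. \tag{5.7}$$

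*Proof.* For $s=\varrho*\omega$ write $H(s+\zeta)=H_s(\zeta)+\Xi_s(\zeta)$. With $a=J\zeta$,
$$\Xi_s(\zeta)=\mathcal E(s)+\int\Big[\mathcal E'(s)a+\tfrac32(s^2-1)(a^2-c)+(1-\eta(a/\delta))p_s(a)\Big]\ge-CL^2. \tag{5.8}$$
Similarly, with $a=Jy$,
$$\mathcal E_J(s+y)=\tfrac12\|y\|_\Lambda^2+\mathcal E(s)+\int\Big[\mathcal E'(s)a+\tfrac32(s^2-1)a^2+sa^3+\tfrac14a^4\Big].$$
Let $\|z\|_\infty\le\delta/\ell$. Compare the two integrands separately on $\{|Jy|\le\delta/2\}$ and on its complement. Using (5.4) and $c\le\delta^2$, we get
$$\Big|\tfrac12\|y\|_\Lambda^2+\Xi_s(y+z)-\mathcal E_J(s+y)\Big|\lesssim\delta\big(n_\omega+\|Jy\|_2^2+\|Jy\|_4^4\big). \tag{5.9}$$

Let $E_\omega=\{\Phi\ge r,\ \omega_Qm_Q(Ju)\ge0\text{ for all }Q\}$, and suppose that $\pi(E_\omega)>0$. Let $\mu_\omega$ be the law of $u-s$ under $\pi(\cdot|E_\omega)$. Then
$$\theta\log\frac{Z_s}{Z\pi(E_\omega)}=\theta\operatorname{Ent}(\mu_\omega|\nu_s)+\mathbb E_{\mu_\omega}\Xi_s.$$
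By (F3) there is a coupling $u=s+y+z$, with $z\sim\nu_s$, for which the right side is at least
$$\mathbb E\Big[\tfrac{1-C\delta}2\|y\|_\Lambda^2+\Xi_s(y+z)\Big].$$

Put $v=s+y$. On $\{\|z\|_\infty\le\delta/\ell\}$ we have $\mathcal E_J(v)\ge r$, and Lemma 5.3 applies to $Jv$. With (5.6), it gives $n_\omega+\|y\|_\Lambda^2+\|Jy\|_4^4\lesssim\mathcal E_J(v)$. By (5.9) the bracket is then at least $(1-C\delta)\mathcal E_J(v)$. On the negligible complement it is at least $-CL^2$. Using Lemma 5.4(iii) and $n_\omega\lesssim\mathcal E_J(v)$ once more, we obtain
$$\theta\log\frac{Z_1}{Z\pi(E_\omega)}\ge(1-C\delta)r+\delta n_\omega-1.$$

At most $2(2L^2)^n$ labels have $n_\omega=n$, and $\delta/\theta\ge\ell^{20}$. Summing over labels gives
$$Z\,\pi(\Phi\ge r)\le4Z_1\exp\big(-[(1-C\delta)r-1]/\theta\big).$$
The case $r=0$ bounds $Z$ from above. Also $Z\ge Z_1/2$, since $\Xi_1(z)=0$ when $\|Jz\|_\infty\le\delta$. This proves the tail bound. It implies $\mathbb E_\pi e^{(1-C'\delta)\Phi/\theta}\le e^{C'/\theta}$, and (5.7) follows from the entropy inequality. □

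*Proof of Proposition 4.2.* Let $d$ be the signed distance to $L\Gamma_0$. Interpolate $\tanh(d/\sqrt2)$ smoothly to $\pm1$ at distance $\sqrt L$, apply $J$, and call the result $v$. Then $\mathcal E_J(v)=(\tau|\Gamma_0|+o(1))L$.

Let $\omega_Q$ be the sign of $m_Q(v)$ and put $y=v-s$. We have $\|y\|_1+\|\Lambda y\|_1\lesssim L$. For $\|z\|_\infty\le\delta/\ell$, (5.9) gives
$$H(v+z)-H_s(z)=\Xi_s(y+z)+\tfrac12\|y\|_\Lambda^2+O(\delta L)=\mathcal E_J(v)+O(\delta L).$$
By Lemma 5.4 and the upper bound on $Z$,
$$\pi(\|u-v\|_\infty\le\delta/\ell)\ge e^{-(\tau|\Gamma_0|+o(1))L/\theta}.$$
Under $\Pi_N$ the high modes are independent of $Pu$ and small in $H^{-1}$. By Lemma 5.1(iii), the same lower bound holds for $\Pi(\|u-\chi_0\|_{H^{-1}}\le r_\varepsilon)$ if $r_\varepsilon\to0$ slowly. The conditioned measure has density at most the reciprocal of this probability. □

### 5.4 Estimate for the stress and the Gibbs–Thomson law

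**Proposition 5.7.** Along a sequence $L\to\infty$, let $u$ have law $\mu\le e^{KL/\theta}\pi$, with $|m(u)|\le m_1<1$. Suppose that $u(L\cdot)\to\chi$ in law in $H^{-1}$. Let $h=h(u)\in\mathcal X$ satisfy $m(h)=m(H'(u))$, $\mathbb E\|\nabla h\|_2^2\lesssim L^{-2}$, and
$$\mathbb E\langle H'(u)-h,X(u)\rangle=\theta\,\mathbb E\operatorname{div}_0X(u) \tag{5.10}$$
for all locally Lipschitz $X$ such that $X$ and $DX$ grow polynomially. Then
$$\liminf\Big(\frac{L^2}2\mathbb E\|\nabla h\|_2^2+\frac\alpha L\mathbb E\Phi(u)\Big)\ge\mathbb E\,\mathcal S_\alpha(\chi).$$

*Proof.* Let $\Omega_0=\{\Phi(u)\le(K+1)L\}$. Its complement is negligible by Proposition 5.6. On $\Omega_0$, let $v_*$ be a minimizer in the definition of $\Phi(u)$. By (5.6) and Sobolev embedding, $\|v_*-Jv_*\|_q\lesssim N^{-1/2}L^{1/2}$ for $2\le q\le4$. Therefore, on $\Omega_0$,
$$\|u\|_4^4\lesssim L^2,\qquad|m(h)|=|m(f(Ju))-3c\,m(u)|\lesssim\delta. \tag{5.11}$$
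Put $\mathsf M=L+L^2\,\mathbb E|m(h)|$. By Poincaré's inequality, $\mathbb E\|h\|_1\lesssim\mathsf M$.

**Step 1: a coupling in $L^1$.** Let $\mathsf p(a)=\min\{1,(a+\frac12)_+\}$, so that $\mathsf p(a)+\mathsf p(-a)=1$. Given $u$, draw a label $\omega$ with probability
$$\phi_\omega(u)=\prod_Q\mathsf p\big(\omega_Qm_Q(Ju)\big),$$
and put $s=\varrho*\omega$. On $\Omega_0$, Lemma 5.3 applies to $Jv_*$. Thus, for $2\le q\le4$,
$$n_\omega+\#\{Q:|m_Q(Ju)|\le\tfrac12\}+\|Jv_*-s\|_q^q+\|v_*-s\|_q^q\lesssim L. \tag{5.12}$$

Apply (5.10) to $\phi_\omega X$. It shows that, conditionally on $\omega$, the field $\zeta=u-s$ satisfies the hypothesis of Lemma 5.5 with
$$g=h-\Xi_s'(\zeta)+\theta P_0\phi'_\omega/\phi_\omega .$$
By (5.12), $\sum_\omega\|\phi_\omega'(u)\|_1\lesssim L$ on $\Omega_0$. By (5.8), with $a=J\zeta$,
$$\|\Xi_s'(\zeta)\|_1\lesssim n_\omega+\int_{\{|a|\ge\delta\}}(a^2+|a|^3)\lesssim L,$$
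because $|a|\le2|Jv_*-s|$ on the domain of integration. Hence $\mathbb E\|g\|_1\lesssim\mathsf M$.

Lemma 5.5 gives a decomposition
$$u=v+z,\qquad v=s+y,\qquad\mathbb E\|y\|_1\lesssim\mathsf M, \tag{5.13}$$
in which $z$ has conditional law $\nu_s$ given $\omega$. We remove from $\Omega_0$ the negligible event $\{\|z\|_\infty>\delta/\ell\}$. Then $|y|\le2|v_*-s|$ wherever $|y|\ge\delta$. So on $\Omega_0$,
$$\|y\|_q^q\lesssim L+\delta\|y\|_1\qquad(2\le q\le4). \tag{5.14}$$

**Step 2: the stress.** Take a fixed trigonometric polynomial vector field on $\mathcal D$ and rescale it to $x\mapsto LB(x/L)$. We keep the name $B$; its derivatives are bounded. Let $\mathsf B$ be the traceless symmetric part of $\nabla B$, and set
$$X_B(u)=P\big(B\cdot\nabla u+\Lambda^{-1}\operatorname{div}(\mathsf B\nabla u)\big).$$
The second term is chosen to cancel the singular product $\nabla u\otimes\nabla u$: we have $\langle\Lambda u,X_B\rangle=-\int u^2\operatorname{div}B$. Consequently $\langle H'(u),X_B(u)\rangle=\mathcal T(u)$, where
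$$\mathcal T(u)=\int\mathsf t(x,u)\,dx,\qquad\mathsf t(\cdot,u)=V'(Ju)\,\mathcal Ku-\big(u^2+V(Ju)\big)\operatorname{div}B,$$
$$\mathcal Ku=[J,B\cdot\nabla]u+J\Lambda^{-1}\operatorname{div}(\mathsf B\nabla u).$$
We use these formulas to define $\mathcal T$ on all of $L^4$.

We have $|\mathcal Ku|\le k_1*|u|$ with $\|k_1\|_*\lesssim\ell$. Indeed, after an integration by parts the commutator contributes $O(1)$, and so does each dyadic frequency block of $\nabla J\Lambda^{-1}$ and $\nabla^2J\Lambda^{-1}$.

The number $\operatorname{div}_0X_B$ is linear in $B$, is unchanged when $B$ is translated, and vanishes for constant $B$. So it is zero. For scalar functions $G$, (5.10) therefore gives
$$\mathbb E\,G(u)\big(\mathcal T(u)-\langle h,X_B\rangle\big)=\theta\,\mathbb E\langle G'(u),P_0X_B\rangle. \tag{5.15}$$
Moreover,
$$\langle h,X_B\rangle=-\int u\operatorname{div}(hB)+O(\|\nabla h\|_2\|u\|_2), \tag{5.16}$$
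and the error has expectation $O(1)$.

Expand $\mathcal T(s+y)=\sum_{q=0}^4\mathcal T_q(y)$ into homogeneous parts. For $q\ge2$, the part $\mathcal T_q$ comes from a $q$-linear form of norm $O(\ell)$ on $L^q$. The functions $s$, $V'(s)$ and $B$ have only low frequencies, so
$$\mathcal Ks=\Lambda^{-1}\operatorname{div}(\mathsf B\nabla s),\qquad\mathcal K^*V'(s)=\operatorname{div}(\mathsf B\nabla\Lambda^{-1}V'(s)).$$
Together with $2s+V'(s)=f(s)-3cs$ and (5.4), this gives
$$|\mathcal T_0|\lesssim n_\omega,\qquad|\mathcal T_1(y)|\lesssim n_\omega^{1/2}\|y\|_2+c\|y\|_1. \tag{5.17}$$
In particular, by (5.14),
$$|\mathcal T(v)|\lesssim\ell(L+\delta\|y\|_1)\quad\text{on }\Omega_0. \tag{5.18}$$

**Step 3: the thermal stress cancels.** We claim that
$$\mathbb E|\mathcal T(u)-\mathcal T(v)|\lesssim\ell\delta\,\mathsf M. \tag{5.19}$$
Every term in the expansion of
$$\mathcal T(s+y+z)-\mathcal T(s+y)-\mathcal T(s+z)+\mathcal T(s)$$
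contains both $y$ and $z$. On $\Omega_0$ this expression is therefore $O(\ell\delta(\|y\|_1+\|y\|_3^3))$. It remains to bound $\mathcal T(s+z)-\mathcal T(s)$ for a given label. By (F3), its variance is $O(\theta\ell^2L^2)$, which suffices because $\sqrt\theta\le\delta$.

For its mean, let $\mathsf d(x,s)=\mathsf t(x,s+z^s)-\mathsf t(x,s)$. Every term of $\mathsf d$ contains $z^s$. By Lemma 5.4(i) and (ii), outside a negligible event,
$$|\mathsf d(x,s)-\mathsf d(x,s')|\le C\delta|s-s'|(x)+(k_2*|s-s'|)(x),\qquad\|k_2\|_*\lesssim\ell\delta.$$
At each $x$, take $s'$ to be the constant $\omega(x)$. Since $\mathsf t$ is even in $u$, we have $\mathbb E\,\mathsf d(x,-1)=\mathbb E\,\mathsf d(x,1)$. By (5.4), the mean is thus
$$\mathbb E\,\mathcal T(1+z^1)-\mathcal T(1)+O(\ell\delta n_\omega+1).$$
The first difference is linear in $B$ and vanishes for constant $B$. It is unchanged when $B$ is translated, because $\nu_1$ is translation invariant. So it is zero, and (5.19) follows.

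**Step 4: the mean of $h$.** We show that
$$\mathsf M\lesssim\ell L. \tag{5.20}$$
Let $e_1,e_2,\dots$ be the nonconstant real trigonometric basis functions on $\mathcal D$, and put $u_i=\int_{\mathcal D}u(Lx)e_i(x)dx$. There are fixed $i_0$ and $\kappa_0>0$ such that $\sum_{i\le i_0}u_i^2\ge\kappa_0$ on $\Omega_0$ for large $L$. Otherwise (F1) would produce a constant $\pm1$ of modulus at most $m_1$.

Use (5.15) with $\operatorname{div}B=e_i$ and $G=u_i\tanh(Lm(h))$, and sum over $i\le i_0$. The mean of $h$ contributes
$$L^2m(h)\tanh(Lm(h))\sum_{i\le i_0}u_i^2\ge\kappa_0\big(L^2|m(h)|-L\big).$$
The contribution of $P_0h$ is $O(L\|u\|_2\|\nabla h\|_2)$, which has expectation $O(L)$.

To bound the right side of (5.15), note that the derivative of $m(h)=m(2Ju+V'(Ju))$ in a direction $Y$ is $m((2+V''(Ju))JY)$. Insert $JX_B=B\cdot\nabla Ju+\mathcal Ku$ and integrate the first term by parts. By (5.11) the result is $O(\ell)$. Also, $m(X_B)$ and the derivative of $u_i$ along $X_B$ are $O(1)$. So the right side of (5.15) is $O(\theta\ell L)$.

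With (5.18) and (5.19) we get $\mathsf M\lesssim\ell L+\ell\delta\mathsf M$. This proves (5.20).

**Step 5: $u$ is almost a critical point.** Let $R=\Lambda^{-1}H'(u)$. We show that
$$\mathbb E\|R\|_\infty^2\lesssim\delta^2. \tag{5.21}$$
Put $\tilde v=-\Lambda^{-1}V'(Ju)$. The kernels of $(1-J)\Lambda^{-1}$ and $(1-J^2)\Lambda^{-1}$ are $O(N^{-1/2})$ in $L^4$. By (5.11), on $\Omega_0$,
$$\|u-\tilde v\|_\infty+\|Ju-\tilde v\|_\infty\lesssim\|R\|_\infty+L^{-1}. \tag{5.22}$$
At a positive maximum of $\tilde v$ we have $V'(Ju)=-\Lambda\tilde v\le0$, so $Ju\le2$ there. The same argument applies to $-\tilde v$. Hence $\|Ju\|_\infty\lesssim1+\|R\|_\infty$.

Take an even integer $p\in[\ell,\ell+2]$, and use (5.10) with
$$X=\Lambda^{-1}P\big(\|R\|_p^{2-p}R^{p-1}\big).$$
Then $\langle H'(u),X\rangle=\|R\|_p^2$ and $|\langle h,X\rangle|\le\|\Lambda^{-1}h\|_p\|R\|_p$.

The derivative of $R\mapsto\|R\|_p^{2-p}R^{p-1}$ is a multiplication operator plus an operator of rank one. As a measure on $\mathcal D_L^2$, it has total variation $O(pL^{4/p})=O(\ell)$. The divergence $\operatorname{div}_0X$ is the integral, against this measure, of the kernel of
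$$\big(1+\Lambda^{-1}JV''(Ju)J\big)P_0P\Lambda^{-1}.$$
This kernel is bounded by $C(\ell+\|Ju\|_\infty^2)$. Thus
$$\mathbb E\|R\|_\infty^2\lesssim\mathbb E\|\Lambda^{-1}h\|_\infty^2+\theta\ell^2\big(1+\mathbb E\|R\|_\infty^2\big).$$
Fourier series give $\|\Lambda^{-1}h\|_\infty\lesssim|m(h)|+\ell\|\nabla h\|_2$. Now (5.21) follows from (5.11).

**Step 6: a regular profile.** Let
$$\Omega_1=\Omega_0\cap\{\|R\|_\infty\le\ell\delta,\ \|y\|_1\le\ell^3L\}.$$
By (5.13), (5.20) and (5.21), $\mathbb P(\Omega_1^c)\lesssim\ell^{-2}$. By (5.18), $\mathbb E[|\mathcal T(v)|;\Omega_1^c]=o(L)$.

On $\Omega_1$ put $\hat v=-\Lambda^{-1}V_0'(Jv)$. This function is bounded and has bounded gradient. By (5.22), each of $u,v,Jv,Jv_*$ is uniformly within $C\ell\delta$ of $\hat v$. The identities
$$\hat v-s=-\Lambda^{-1}\big(V_0'(Jv)-V_0'(s)+\mathcal E'(s)\big),\qquad\mathcal E'(\hat v)=V_0'(\hat v)-V_0'(Jv)$$
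give
$$\|\hat v-v\|_1+\|\mathcal E'(\hat v)\|_1\lesssim\ell^3L,\qquad\|\hat v-v\|_\infty+\|\mathcal E'(\hat v)\|_\infty\lesssim\ell^{-9}. \tag{5.23}$$
So both functions are $O(\ell^{-3}L^{1/q})$ in $L^q$ for $q\ge2$. We draw three conclusions, uniformly on $\Omega_1$.

*(a) Energy.* Since $F$ is convex on each component of $\{|a|\ge0.6\}$, Taylor's formula gives
$$\mathcal E(Jv_*)\ge\mathcal E(\hat v)-C\ell\delta\|\mathcal E'(\hat v)\|_1-C(\ell\delta)^2\big|\{|Jv_*|\le0.9\}\big|.$$
Hence $\mathcal E(\hat v)\le\Phi(u)+o(L)$.

*(b) Stress.* By (5.23) and the expansion in Step 2, $\mathcal T(v)=\mathcal T(\hat v)+o(L)$. In $\mathcal T(\hat v)$ we may replace $J$ by $1$, since
$$\|(1-J)g\|_2+\|[J,B\cdot\nabla]g\|_2\lesssim N^{-1}\|\nabla g\|_2.$$
Replacing $c$ by $0$ then costs $O(c\|\hat v^2-1\|_1+c\|\nabla\hat v\|_2^2)=o(L)$. Finally, $\Lambda^{-1}V_0'(\hat v)=\Lambda^{-1}\mathcal E'(\hat v)-\hat v$. We obtain
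$$\mathcal T(v)=-\int\nabla B:\hat\Sigma+o(L),\qquad\hat\Sigma=e(\hat v)\,\mathrm{Id}-\nabla\hat v\otimes\nabla\hat v .$$

*(c) Discrepancy.* We show that $D=(\frac12|\nabla\hat v|^2-F(\hat v))_+$ satisfies $\int D=o(L)$. By (5.23), translates of $\hat v$ converge in $C^1_{\rm loc}$, along subsequences, to bounded entire solutions. So $\|D\|_\infty\to0$ by (F2). For fixed $\kappa\in(0,\frac12)$, the set $\{||\hat v|-1|\ge\kappa\}$ has area $O(L/\kappa^2)$ and thus contributes $o(L)$.

For its complement, take the odd continuous function $g$ with $g(a)=a-1$ for $|a-1|\le\kappa$, constant for $a\ge1+\kappa$, and linear on $[\kappa-1,1-\kappa]$. Then $fg\ge0$ and $g^2\lesssim F$. Testing $\mathcal E'(\hat v)$ with $g(\hat v)$ gives
$$\int_{\{||\hat v|-1|<\kappa\}}|\nabla\hat v|^2\le2\kappa\|\nabla\hat v\|_2^2+C\|\mathcal E'(\hat v)\|_2L^{1/2}\le C\kappa L+o(L).$$
Since $\kappa$ is arbitrary, the claim follows.

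**Step 7: the limit.** On $\mathcal D$ define
$$w_L=L(P_0h)(L\cdot),\qquad\mathfrak e_L=1_{\Omega_1}Le(\hat v)(Lx)dx,\qquad\Sigma_L=1_{\Omega_1}L\hat\Sigma(Lx)dx.$$
Pass to a subsequence realizing the lower limit. By (F1) and Skorokhod's theorem we may assume that, almost surely, $u(L\cdot)\to\chi$ in $L^2$, $w_L\rightharpoonup w$ in $H^1$, and $(\mathfrak e_L,\Sigma_L)\rightharpoonup(\mathfrak e,\Sigma)$.

Pointwise, $-D\,\mathrm{Id}\le\hat\Sigma\le e(\hat v)\mathrm{Id}$ and $\operatorname{tr}\hat\Sigma\ge e(\hat v)-D$. By (c) and (F1), the inequalities in (4.1) hold for $(\mathfrak e,\Sigma)$. By (a) and Fatou's lemma, the lower limit in the proposition is at least $\mathbb E[\frac12\|\nabla w\|_2^2+\alpha\mathfrak e(\mathcal D)]$.

For $g\in C^1_b$ and two fields $B,B'$, use (5.15) for $B$ with
$$G=g(u_1,\dots,u_i)\,m(u\operatorname{div}B').$$
Subtract the same identity with $B$ and $B'$ exchanged. The terms containing $m(h)$ cancel exactly, and the right side is $O(\theta)$. Divide by $L$ and use (5.16), (5.19), (5.20) and (b). On $\Omega_0$ the remaining terms are bounded by $C(1+\|\nabla w_L\|_2)$, so we may pass to the limit:
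$$\mathbb E\,g\,\Big[\mathfrak l(B)\int\chi\operatorname{div}B'-\mathfrak l(B')\int\chi\operatorname{div}B\Big]=0,\qquad\mathfrak l(B)=\int\nabla B:d\Sigma-\int\chi\operatorname{div}(wB).$$

Replace $(w,\mathfrak e,\Sigma)$ by its conditional expectation given $\chi$. The inequalities in (4.1) are preserved. The bracket now vanishes almost surely, for all $B,B'$ by density. Since $\chi$ is not constant, $\mathfrak l(B)$ is a multiple of $\int\chi\operatorname{div}B$. Adding a constant to $w$ gives a Gibbs–Thomson triple for $\chi$. Jensen's inequality completes the proof. □

### 5.5 The proof of Theorem 4.5

Let $\mu_t=\rho_t\pi$ be the law of the solution of (5.3). By (5.2), $\rho_t\le e^{KL/\theta}$ for all $t$, with $K=\tau|\Gamma_0|+1$.

On each hyperplane of fixed mass, (5.3) is a reversible elliptic diffusion. So for $t>0$ the density $\rho_t$ is smooth on that hyperplane, and is either positive or identically zero there. Put
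$$h=\theta P_0(\log\rho_t)'+m(H'(u)),$$
where only derivatives along the hyperplane occur. Whenever $\mathbb E\|\nabla h\|_2^2<\infty$, integration by parts gives (5.10).

In the original time variable let
$$\mathcal F(t)=\frac\theta L\operatorname{Ent}(\mu_{L^3t}|\pi),\qquad I(t)=L^2\,\mathbb E_{\mu_{L^3t}}\|\nabla h\|_2^2.$$
The entropy dissipation identity reads $\mathcal F'=-I$. With (5.2) it gives
$$\int_0^Te^{-\alpha t}(I+\alpha\mathcal F)\,dt+e^{-\alpha T}\mathcal F(T)=\mathcal F(0)\le\tau|\Gamma_0|+o(1). \tag{5.24}$$

By reversibility, the process reversed at time $L^3T$ is the Doob transform of the stationary process by $\rho_{L^3T-t}$. Its drift is therefore $\Delta H'-2\Delta h$. Subtracting the backward equation from the forward one eliminates $H'$. In the original variables,
$$u(t)=u(0)+\int_0^t\Delta w^\varepsilon\,dr+\tfrac12\big(M_t-\hat M_T+\hat M_{T-t}\big),\qquad w^\varepsilon=Lh(L\cdot).$$
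Here $M$ and $\hat M$ both have the law of $\sqrt{2\varepsilon\theta}\,P\nabla\cdot W$, so they tend to zero in $C([0,T];H^{-3})$. Also $\mathbb E\|\nabla w^\varepsilon\|_2^2=I$. Hence $u$ is tight in $C([0,T];H^{-3})$, and every limit satisfies
$$\mathbb E\int_0^Te^{-\alpha t}\|\partial_t\chi\|_{-1}^2dt\le\liminf\int_0^Te^{-\alpha t}I\,dt. \tag{5.25}$$

By Proposition 5.6, with probability $1-o(1)$ we have $\Phi(u)\le(K+1)L$ at all points of a time grid of mesh $L^{-q}$, for any fixed $q$. The dimension of (5.3), its noise coefficient and the moments of its drift are polynomial in $L$. So for large $q$ the oscillation in $L^2$ between grid points tends to zero in probability. Thus $\sup_t\|u(t)\|_{L^2(\mathcal D)}$ is bounded in probability, and interpolation gives tightness in $C([0,T];H^{-1})$.

By (F1), conservation of mass and continuity, every limit takes values in $\{\chi\in\mathcal B:\tau|\Gamma|\le K+1\}$.

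Fix $t$ along a convergent sequence. Proposition 5.7 and (5.7) give
$$\liminf\big(\tfrac12I(t)+\alpha\mathcal F(t)\big)\ge\mathbb E\,\mathcal S_\alpha(\chi_t),$$
since only subsequences with bounded $I(t)$ matter. Likewise, (5.7) and (F1) give $\liminf\mathcal F(T)\ge\tau\,\mathbb E|\Gamma_T|$. Now (4.2) follows from (5.24), (5.25) and Fatou's lemma. □

### 5.6 Final step: identification of the limit

This part is deterministic and takes place on $\mathcal D$. Constants may depend on the smooth solution $\bar\chi$.

**Lemma 5.8.** For a Gibbs–Thomson triple, the measure $\Sigma'=\Sigma-\tau\,\mathbf t\otimes\mathbf t\,\mathcal H_\Gamma$ satisfies $0\le\Sigma'\le(\mathfrak e-\tau\mathcal H_\Gamma)\mathrm{Id}$.

*Proof.* At $\mathcal H_\Gamma$-almost every $x_0$, the blow-up of $\Sigma$ is the matrix $\mathsf A=d\Sigma/d\mathcal H_\Gamma(x_0)$ times length on the tangent line. Test (4.1) with $B((x-x_0)/r)$, where $B\in C^1_c$. The right side is $O(r^{1/2}\|w\|_{H^1})$. So the blow-up is divergence free, which means $\mathsf A\mathbf n=0$.

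Thus $\mathsf A=a\,\mathbf t\otimes\mathbf t$, and (4.1) gives $a=d\mathfrak e/d\mathcal H_\Gamma\ge\tau$. For the parts singular to $\mathcal H_\Gamma$, the claim is contained in (4.1). □

Let $d$ be the signed distance to $\bar\Gamma_t$, with the sign of $\bar\chi$. Choose a smooth field $\xi=\zeta(d)\nabla d$ supported in a tube around $\bar\Gamma_t$, with $\zeta(d)=1-d^2$ near $0$ and $0\le\zeta<1$ elsewhere. Let $\varpi$ be a smooth function with the sign of $d$, equal to $d$ near $\bar\Gamma_t$. Put
$$\psi=-\frac\tau2\operatorname{div}\xi+\varpi,\qquad\beta_t(\chi)=\tau|\bar\Gamma_t|+\int(\chi-\bar\chi)\psi .$$
Then $\psi=\bar w$ on $\bar\Gamma_t$. The relative energy is
$$\mathcal R_t(\chi)=\tau|\Gamma|-\beta_t(\chi)=\tau\int_\Gamma(1-\xi\cdot\mathbf n)+\int|\chi-\bar\chi||\varpi|\ge0.$$
For a triple, write $\mathcal R^+=\mathfrak e(\mathcal D)-\beta_t(\chi)\ge\mathcal R_t(\chi)$.

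**Lemma 5.9.** For all $C_*,\kappa>0$ there is $r_0>0$ with the following property. If $t\le T$ and a triple for $\chi$ satisfies $\|\nabla w\|_2\le C_*$ and $\mathcal R^+\le r_0$, then $\Gamma$ is the normal graph over $\bar\Gamma_t$ of a function $g$ with $\|g\|_{W^{1,\infty}}\le\kappa$. Moreover, $\chi=\bar\chi$ outside the region between the two curves.

*Proof.* It suffices to prove the conclusion for large $j$ along any sequence with $\mathcal R_j^+\to0$ and $t_j\to t$. Then $\chi_j\to\bar\chi_t$ in $L^1$ and $\mathcal H_{\Gamma_j}\rightharpoonup\mathcal H_{\bar\Gamma_t}$. By Lemma 5.8,
$$\Sigma_j-\tau\,\xi^\perp\otimes\xi^\perp\mathcal H_{\Gamma_j}\to0\quad\text{in total variation}.$$
Testing (4.1) with $B=\xi$ bounds $m(w_j)$. So $w_j$ is bounded in $H^1$. We now drop the index $j$.

Take orthonormal coordinates centred at a point $x_0$. If $x_0\in\bar\Gamma_t$, let the second axis point along the normal. Let $Q_r=(-r,r)^2$. Choose an even cutoff $\eta_r=\eta(\cdot/r)$, with $\eta$ as in Section 5.2 and nonincreasing on $[0,\infty)$. Let $\phi$ increase smoothly from $0$ to $1$ within $(-r,r)$.

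For $\{i,i'\}=\{1,2\}$, test (4.1) with $\phi(x_i)\eta_r(x_1)\eta_r(x_2)$ times the $i$-th unit vector. By Sobolev embedding and the trace theorem on straight lines, the right side is at most $Cr^{1/2}$, however steep $\phi$ is. Hence
$$\int_{Q_r}\phi'(x_i)\,d\Sigma_{ii}\le\int_{\{x_i>0\}}|\eta_r'(x_i)|\eta_r(x_{i'})\,d\Sigma_{ii}+\int\eta_r(x_i)|\eta_r'(x_{i'})|\,d|\Sigma_{12}|+Cr^{1/2}.$$
The right side does not depend on $\phi$. Given a small $\kappa'>0$, take first $r$ small and then $j$ large. The right side is then at most $\tau(\iota_i+\kappa')$, where $\iota_i=1$ if $i=1$ and $x_0\in\bar\Gamma_t$, and $\iota_i=0$ otherwise.

Since $\Sigma_{ii}\ge\tau\mathbf n_{i'}^2\mathcal H_\Gamma$ and $\phi$ is arbitrary, the coarea formula gives
$$\sum_{x\in\Gamma\cap Q_r,\ x_i=a}|\mathbf n_{i'}(x)|\le\iota_i+\kappa'\qquad\text{for almost every }a. \tag{5.26}$$
If $\iota_i=0$, the coarea formula also implies that $|\mathbf n_{i'}|\le\kappa'$ almost everywhere on $\Gamma\cap Q_r$.

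For $x_0\notin\bar\Gamma_t$, both components of $\mathbf n$ are small, so $\Gamma\cap Q_r$ is a null set. A finite covering shows that $\chi=\bar\chi$ outside any given tube around $\bar\Gamma_t$, for large $j$.

For $x_0\in\bar\Gamma_t$, we get $|\mathbf n_1|\le\kappa'$. Then (5.26) with $i=1$ shows that almost every vertical segment meets $\Gamma\cap Q_r$ at most once. Since $\chi=-1$ at the bottom of $Q_r$ and $\chi=1$ at the top, we have $\mathbf n_2>0$.

Another finite covering gives $|\mathbf n-\nabla d|\le C\kappa'$ almost everywhere on $\Gamma$. In tubular coordinates, $\chi$ is therefore nondecreasing along a wide cone of directions. So $\{\chi=1\}$ is the region above a graph with Lipschitz constant $O(\kappa')$. □

**Proposition 5.10.** There is $\alpha>0$ with the following property. Let $\chi\in H^1(0,T;H^{-1})$ take values in $\mathcal B$, with $\chi(0)=\bar\chi(0)$. Then the expression inside the expectation in (4.2) is at least
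$$\tau|\bar\Gamma_0|+\int_0^Te^{-\alpha t}\mathcal R_t(\chi_t)\,dt.$$

*Proof.* Write $\partial_t\chi=\Delta w_1$ and $\beta(t)=\beta_t(\chi_t)$. By (1.2), $\frac d{dt}\tau|\bar\Gamma_t|=\langle\partial_t\bar\chi,\psi\rangle$. Therefore
$$\dot\beta=-\int\nabla w_1\cdot\nabla\psi+\int(\chi-\bar\chi)\partial_t\psi .$$
Let $t\in(0,T)$ be a time at which $\chi$ is differentiable in $H^{-1}$. We claim that every triple for $\chi_t$ satisfies
$$\tfrac12\|\nabla w_1\|_2^2+\tfrac12\|\nabla w\|_2^2+\dot\beta\ge-C_1\mathcal R^+. \tag{5.27}$$

The left side is at least $\frac12\|\nabla w\|_2^2-C$. So (5.27) is immediate if $\|\nabla w\|_2$ is large or $\mathcal R^+\ge r_0$. In the remaining case Lemma 5.9 applies.

The function $1-\xi\cdot\mathbf n$ dominates a multiple of $d^2+|\mathbf n-\nabla d|^2$ in the tube. Hence $\|g\|_{H^1}^2\lesssim\mathcal R_t$. Shifting normal lines by $g$ times a cutoff gives a uniformly bi-Lipschitz map $\Theta$. It equals the identity outside the tube, and
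$$\chi\circ\Theta=\bar\chi,\qquad\|\Theta-\mathrm{id}\|_{H^1}^2\lesssim\mathcal R_t.$$
Put $\phi=\psi+(\bar w-\psi)\circ\Theta^{-1}$. This Lipschitz function equals $\psi$ on $\Gamma$.

*The potential $w_1$.* Let $\varphi\ge0$ be Lipschitz and vanish outside one phase of $\chi_t$. Then $t'\mapsto\int\chi_{t'}\varphi$ has an extremum at $t$, so $\int\nabla w_1\cdot\nabla\varphi=0$. The function $\psi-\phi$ is a signed sum of four such functions. Thus
$$\tfrac12\|\nabla w_1\|_2^2-\int\nabla w_1\cdot\nabla\psi\ge-\tfrac12\|\nabla\phi\|_2^2. \tag{5.28}$$

*The potential $w$.* Let $B(t,x)$ be a smooth field that equals the velocity vector on $\bar\Gamma_t$ and is divergence free in the tube. To construct it, extend the velocity along normals, divide by the Jacobian of the tubular coordinates, and cut off outside the tube. Equation (1.2) says that
$$\int\nabla\bar w\cdot\nabla\varphi+\int\bar\chi\operatorname{div}(\varphi B)=0\qquad\text{for }\varphi\in H^1.$$
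Apply this to $\varphi\circ\Theta$ and change variables. Since $\nabla\bar w$ is bounded, and $\operatorname{div}B=0$ wherever $\Theta\ne\mathrm{id}$,
$$\Big|\int\nabla\phi\cdot\nabla\varphi+\int\chi\operatorname{div}(\varphi B)\Big|\lesssim\mathcal R_t^{1/2}\|\nabla\varphi\|_2 .$$
Take $\varphi=w-\phi$ and use Young's inequality. Since $\phi=\psi$ on $\Gamma$,
$$\tfrac12\|\nabla w\|_2^2-\tfrac12\|\nabla\phi\|_2^2\ge-\int\chi\operatorname{div}((w-\psi)B)-C\mathcal R_t. \tag{5.29}$$

By (5.28), (5.29), (4.1) and Lemma 5.8, the left side of (5.27) is at least $-Y-C\mathcal R^+$, where
$$Y=\tau\int_\Gamma\mathbf t\cdot\nabla B\,\mathbf t-\int\chi\operatorname{div}(\psi B)-\int(\chi-\bar\chi)\partial_t\psi .$$

*The term $Y$.* It is the time derivative of the relative energy when $\chi$ is transported by the flow of $B$. This flow also transports $\bar\chi$. Its lift to points $(t,x,\mathbf n)$ therefore preserves the submanifold
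$$\{x\in\bar\Gamma_t,\ \mathbf n=\nabla d\}.$$
The smooth function $1-\xi\cdot\mathbf n$ is comparable to the squared distance from this submanifold. Its derivative along the lifted flow also vanishes there to second order, and so is $O(1-\xi\cdot\mathbf n)$. Likewise $|(\partial_t+B\cdot\nabla)\varpi|\lesssim|\varpi|$. The length and area elements change at bounded rates. Hence $|Y|\lesssim\mathcal R_t$, which proves (5.27).

Take $\alpha=C_1+1$ and minimize over triples in (5.27). This gives
$$\tfrac12\|\partial_t\chi\|_{-1}^2+\mathcal S_\alpha(\chi_t)\ge\alpha\beta-\dot\beta+\mathcal R_t(\chi_t).$$
Multiply by $e^{-\alpha t}$ and integrate. The result follows from $\beta(0)=\tau|\bar\Gamma_0|$ and $\beta(T)\le\tau|\Gamma_T|$. □

*Proof of Theorem 4.3.* Let $\chi$ be any limit given by Theorem 4.5. By (4.2) and Proposition 5.10,
$$\mathbb E\int_0^Te^{-\alpha t}\mathcal R_t(\chi_t)\,dt=0.$$
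So almost surely $\chi_t=\bar\chi_t$ for almost every $t$, and for every $t$ by continuity. The limit is unique and deterministic. Hence $u^\varepsilon\to\bar\chi$ in probability in $C([0,T];H^{-1})$. □
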